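# Steady Navier–Stokes flows with finite Dirichlet integral and bounded circulation are trivial

Claude

*Autonomous unpublished manuscript*

**Abstract.** Leray's Liouville problem asks whether a steady Navier–Stokes flow in $\mathbb R^3$ that has finite Dirichlet integral and vanishes at infinity must be zero. We prove that it must if the circulation $\Gamma=ru_\theta$ about one axis is bounded, or grows at most like $|x|^{1/4}$. We assume no symmetry, no smallness, and nothing further about the other two velocity components. For axisymmetric flows, $|\Gamma|\le Cr^{3/10}$ suffices. We also show that every axisymmetric flow in Leray's class satisfies $u=o(r^{-1/2})$, which removes the logarithm from the known decay estimate. The main tool is an exact sum-of-squares identity through which $\Gamma$ controls the head pressure and the radial velocity.

## 1. Introduction

We consider smooth solutions of
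$$-\Delta u+(u\cdot\nabla)u+\nabla p=0,\qquad \operatorname{div}u=0\qquad\text{in }\mathbb R^3. \tag{1.1}$$
A *D-solution* is a solution with $\nabla u\in L^2(\mathbb R^3)$ and $u(x)\to0$ as $|x|\to\infty$. Every D-solution lies in $L^6$. Whether every D-solution is zero is a well-known problem arising from Leray's work [13]; see [7, Remark X.9.4]. It is open even for axisymmetric flows [20].

Write $x=(x',z)$ and $r=|x'|$, and let $u_r,u_\theta,u_z$ be the cylindrical components of $u$. They may depend on $\theta$ unless we say that $u$ is axisymmetric. The *circulation*, or angular momentum density about the $z$-axis, is
$$\Gamma=ru_\theta=x_1u_2-x_2u_1 .$$
Its supremum is invariant under the Navier–Stokes scaling. Bounded circulation is a natural hypothesis, because the axisymmetric evolution propagates it and blow-up limits inherit it.

### 1.1 Previous results

**Conditions on the whole velocity.** A D-solution vanishes if $u\in L^{9/2}$ (Galdi [7], improved by a logarithm by Chae and Wolf [3]). In the axisymmetric case it vanishes if $|u|\le Cr^{-\alpha}$ with $\alpha>2/3$ (Wang [19], Zhao [22]). Wang and Yang [20] recently weakened this to $|u|\le Cr^{-2/3}\log^{-\gamma}(e+r)$ with $\gamma>1/3$, and removed the symmetry.

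**Conditions on one component.** Vergara-Hermosilla [18] assumes $u\cdot x/|x|\in L^s$ with $3/2<s\le3$. Liu and Luo [14] impose weak Lorentz conditions on one or two fixed components.

**Conditions on the swirl.** The following results all require axial symmetry.

- The case $\Gamma\equiv0$ is due to Koch, Nadirashvili, Seregin and Šverák [8], and to Korobkov, Pileckas and Russo [9].
- Chae and Weng [2] proved triviality if $\Gamma\to0$ at infinity, or if $\Gamma\in L^s$ for some $2\le s<\infty$. Lei, Zhang and Zhao [12] proved results of this kind for ancient solutions.
- Merely bounded $\Gamma$ has been treated under additional hypotheses: a stream function in BMO (Lei and Zhang [11]), bounded scale-invariant energies (Seregin [16]), or periodicity in $z$ (Lei, Ren and Zhang [10]).

To my knowledge, Leray's problem for bounded $\Gamma$ was open even with axial symmetry, and no criterion on the size of $\Gamma$ alone allowed it to grow.

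### 1.2 New results

**Theorem A.** *Let $u\in L^6(\mathbb R^3)$ be a smooth solution of (1.1), for example a D-solution. If $\Gamma$ is bounded, or more generally if $|\Gamma|\le C(1+|x|)^{1/6}$, then $u\equiv0$.*

For D-solutions we can allow faster growth. Define the weighted mean square
$$M(R)=R\int_{\mathbb R^3}\frac{\Gamma^2}{(R^2+|x|^2)^2}\,dx .$$

**Theorem B.** *Let $u$ be a D-solution with $\liminf_{R\to\infty}R^{-1/2}M(R)<\infty$. Then $u\equiv0$. In particular, $u\equiv0$ if $|\Gamma|\le C(1+|x|)^{1/4}$, or if $u_\theta\in L^{4,\infty}(\mathbb R^3)$.*

Theorems A and B assume no symmetry, so any line can serve as the axis. With symmetry we obtain more.

**Theorem C.** *Let $u$ be an axisymmetric D-solution.*

*(a) Suppose that for some $K$ and all $R\ge1$,*
$$\int_{B_R}r^{-1/2}u_\theta^2\,dx\le KR^{11/10}. \tag{1.2}$$
*Then $u\equiv0$. In particular, $u\equiv0$ if $|u_\theta|\le Cr^{-7/10}$, or if $u_\theta\in L^{30/7}(\mathbb R^3)$.*

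*(b) Normalize $p$ to vanish at infinity. With no further hypothesis,*
$$r\,(|u|^2+|p|)\le C\|\nabla u\|_{L^2}^2,\qquad\text{and}\qquad r\,(|u|^2+|p|)\to0\quad\text{as }|x|\to\infty ,$$
*where $C$ is an absolute constant.*

Part (b) improves the estimate $|u|\le C(\log r/r)^{1/2}$ of Choe and Jin [4] and Weng [21], which is also the velocity bound in [20]. By Theorem C, a nontrivial axisymmetric D-solution would have to satisfy
$$\limsup_{r\to\infty}r^{-3/10}\sup_z|\Gamma|=\infty,\qquad \lim_{r\to\infty}r^{-1/2}\sup_z|\Gamma|=0 .$$

We do not exclude this remaining range, so the unrestricted problem stays open. Our criteria also do not contain the $r^{-2/3}$ criteria above. They ask for slightly more decay of $u_\theta$, and for no additional decay of $u_r$ or $u_z$.

### 1.3 The method and its sources

Our focus on the circulation follows Seregin's exclusion of axisymmetric Type I singularities [16]. Its key idea is that bounded circulation, together with scale-invariant energy bounds of any size, forces rigidity. There the energy bounds are the Type I hypothesis, and they allow the Liouville theorem of Nazarov and Ural'tseva [15] to be applied to $\Gamma$.

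Our problem concerns spatial infinity rather than a singular point. A D-solution has no known Type I bound: Hölder's inequality gives only $R^{-1}\int_{B_R}|u|^2=o(R)$. We show that for steady flows an analogous bound *follows* from the bound on $\Gamma$. Indeed, $M(R)$ controls the scale-invariant norms of the two quantities whose product is the energy flux (Corollary 3.2). The energy balance then takes the place of the Liouville theorem for $\Gamma$, and this is why no symmetry is needed.

Testing the momentum equation against a weighted vector field, and using a sign condition on the pressure or head pressure, is an established device. See Frehse and Růžička [6], Seregin and Šverák [17], Chae and Constantin [1], and the swirl-free argument of [9]. The new ingredients here are the identity (3.1), the weighted estimate of Lemma 6.1, and their use in bounding the energy flux.

**Notation.** $B_R$ and $S_R$ are the ball and sphere of radius $R$ about the origin, and $A_R=B_{2R}\setminus B_R$. We write $\omega=\operatorname{curl}u$ and $u_n=u\cdot x/|x|$. Repeated indices are summed. Fix a radial, radially nonincreasing $\chi\in C_c^\infty(B_2)$ with $\chi=1$ on $B_1$, and put $\chi_L(x)=\chi(x/L)$. Then $\chi_L\uparrow1$ as $L\uparrow\infty$.

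## 2. Preliminaries

The following lemma is standard for D-solutions. We include a proof that uses only $u\in L^6$. Let $\mathcal R_j$ denote the Riesz transforms.

**Lemma 2.1.** *Let $u\in L^6$ be a smooth solution of (1.1). After adding a constant to the pressure, $p=\mathcal R_i\mathcal R_j(u_iu_j)\in L^3$, and $u,p\to0$ at infinity. The functions*
$$q=-p,\qquad W=-p-\tfrac12|u|^2$$
*belong to $L^3$ and satisfy*
$$-\Delta W+u\cdot\nabla W=|\omega|^2, \tag{2.1}$$
$$0\le W\le q,\qquad |u|^2\le2q. \tag{2.2}$$

*Proof.* Put $p_0=\mathcal R_i\mathcal R_j(u_iu_j)\in L^3$. Then $H=p-p_0$ is harmonic, and
$$\nabla H=\Delta u-\operatorname{div}(u\otimes u+p_0I).$$
Convolve this with a radial mollifier of radius $L$. The mean value property and Hölder's inequality give $|\nabla H|\le C(L^{-5/2}+L^{-2})$. Hence $H$ is constant, and we take $H=0$.

Next,
$$u=(1-\Delta)^{-1}u-(1-\Delta)^{-1}\operatorname{div}(u\otimes u+pI).$$
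Thus $u\in W^{2,6}+W^{1,3}\subset L^{12}$. Therefore $u\otimes u$ and $p$ belong to $L^6$, and the same formula gives $u\in W^{1,6}$. Since $W^{1,6}(\mathbb R^3)$ is an algebra, $p\in W^{1,6}$ as well. By Morrey's inequality, $u$ and $p$ tend to zero at infinity.

From (1.1) we have
$$\Delta\tfrac12|u|^2=|\nabla u|^2-u\cdot\nabla W,\qquad \Delta p=-\partial_iu_j\,\partial_ju_i=|\omega|^2-|\nabla u|^2 .$$
Adding these gives (2.1). Since $W\to0$ at infinity, the maximum principle gives $W\ge0$. As $q=W+\frac12|u|^2$, (2.2) follows. ∎

For a vector field $Y$, set
$$T[Y]=q\operatorname{div}Y-u_iu_j\,\partial_jY_i .$$
Testing (1.1) with $Y\in C_c^\infty(\mathbb R^3;\mathbb R^3)$ gives
$$\int T[Y]=\int u\cdot\Delta Y=-\int\nabla u:\nabla Y. \tag{2.3}$$
By mollification, the first and last terms are equal for every compactly supported $Y\in W^{1,2}$.

By Hölder's inequality, as $L\to\infty$,
$$L^{-2}\int_{A_L}q\le C\|q\|_{L^3(A_L)}\to0,\qquad L^{-3}\int_{A_L}|u|\le CL^{-1/2}\|u\|_{L^6}\to0. \tag{2.4}$$
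If $|X|\le C/|x|$, then (2.2) gives $|T[\chi_LX]-\chi_LT[X]|\le CL^{-2}q\,\mathbf 1_{A_L}$. Hence
$$\int T[\chi_LX]=\int\chi_LT[X]+o(1)\qquad(L\to\infty). \tag{2.5}$$

Finally, if $\omega\equiv0$, then $u$ is harmonic and in $L^6$, so $u\equiv0$. In each Liouville theorem it therefore suffices to show that $\int_{B_R}|\omega|^2\to0$ along a sequence $R\to\infty$.

## 3. The identity

For $R>0$, put
$$f=\frac1{R^2+|x|^2},\qquad \sigma=2z^2f\,(1+6R^2f).$$
Then $\nabla f=-2f^2x$, $\ \int f^2\,dx=\pi^2/R$, and $0\le\sigma\le14$.

**Proposition 3.1.** *Let $u\in L^6$ be a smooth solution of (1.1). For every $R>0$,*
$$\int_{\mathbb R^3}\frac{2(R^2+z^2)\,W+R^2u_z^2+(x\cdot u-\sigma)^2}{(R^2+|x|^2)^2}\,dx=\int_{\mathbb R^3}\frac{\Gamma^2+\sigma^2}{(R^2+|x|^2)^2}\,dx, \tag{3.1}$$
*as an equality in $[0,\infty]$.*

*Proof.* We use the vector field $X=f\,(x_1,x_2,0)$.

*Step 1: the inertial and pressure terms.* Write $u'=(u_1,u_2)$. Then
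$$\operatorname{div}X=2f-2r^2f^2=2(R^2+z^2)f^2,$$
$$u_iu_j\partial_jX_i=f|u'|^2-2f^2(x'\cdot u')(x\cdot u).$$
Using $q=W+\frac12|u|^2$ and $1/f=R^2+z^2+r^2$, we obtain
$$f^{-2}\,T[X]=2(R^2+z^2)W+(R^2+z^2)u_z^2-r^2|u'|^2+2(x'\cdot u')(x\cdot u).$$
Now $r^2|u'|^2=(x'\cdot u')^2+\Gamma^2$ and $x\cdot u=x'\cdot u'+zu_z$. Therefore
$$T[X]=f^2\big[\,2(R^2+z^2)W+R^2u_z^2+(x\cdot u)^2-\Gamma^2\,\big]. \tag{3.2}$$

*Step 2: the viscous term.* Since $\Delta f=-6f^2+8|x|^2f^3$, we have
$$\Delta X=k\,(x-ze_z),\qquad k=\Delta f-4f^2=-2f^2-8R^2f^3 .$$
Direct differentiation gives
$$\nabla(f+2R^2f^2)=kx,\qquad \nabla\big[z^2(f^2+4R^2f^3)\big]=-kze_z-2\sigma f^2x .$$
Let $P=f+2R^2f^2+z^2(f^2+4R^2f^3)$. Then $0\le P\le8f$ and
$$\Delta X=\nabla P+2\sigma f^2x. \tag{3.3}$$

*Step 3: removing the cutoff.* Fix $R$ and apply (2.3) with $Y=\chi_LX$. Since $|X|\le|x|^{-1}$ and $|\nabla X|\le C|x|^{-2}$,
$$|\Delta(\chi_LX)-\chi_L\Delta X|\le CL^{-3}\mathbf 1_{A_L}.$$
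Since $\operatorname{div}u=0$,
$$\Big|\int\chi_L\,u\cdot\nabla P\Big|=\Big|\int P\,u\cdot\nabla\chi_L\Big|\le CL^{-3}\int_{A_L}|u| .$$
Hence (2.4), (2.5) and (3.3) give
$$\int\chi_LT[X]=\int2\chi_L\,\sigma f^2\,(x\cdot u)+o(1).$$
Insert (3.2) and complete the square:
$$\int\chi_Lf^2\big[2(R^2+z^2)W+R^2u_z^2+(x\cdot u-\sigma)^2\big]=\int\chi_Lf^2(\Gamma^2+\sigma^2)+o(1).$$
Both integrands are nonnegative, because $W\ge0$. Monotone convergence gives (3.1). ∎

**Corollary 3.2.** *Under the same hypotheses there is an absolute constant $C$ such that, for all $R>0$,*
$$\frac1R\int_{A_R}(W+u_n^2)\,dx\le C\,(1+M(R)). \tag{3.4}$$

*Proof.* The right side of (3.1) is at most $(M(R)+C)/R$. On $A_R$ we have $f^2\ge(25R^4)^{-1}$ and
$$R^2u_n^2\le(x\cdot u)^2\le2(x\cdot u-\sigma)^2+2\sigma^2 .$$
Hence $R^{-2}\int_{A_R}(W+u_n^2)\le C(1+M(R))/R$. ∎

When $\Gamma$ is bounded, (3.4) is the steady counterpart of the Type I bound assumed in [16].

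To verify hypotheses on $M$ we use the following observation. Let $0\le\beta<1$. Then
$$\int_{B_R}\Gamma^2\le CR^{3+\beta}\ \text{ for all }R\ge1\quad\Longrightarrow\quad M(R)\le C'R^\beta\ \text{ for all }R\ge1. \tag{3.5}$$
Indeed, a dyadic decomposition gives $M(R)\le CR\sum_{j\ge0}(2^jR)^{\beta-1}$.

## 4. Proof of Theorem A

By (3.5), $M(R)\le CR^{1/3}$ for $R\ge1$. Corollary 3.2 then gives
$$\int_{A_R}(W+u_n^2)\le CR^{4/3}.$$
Test (2.1) with $\chi_R$. Since $\chi_R$ is radial,
$$\int_{B_R}|\omega|^2\le-\int W(\Delta\chi_R+u\cdot\nabla\chi_R)\le\frac C{R^2}\int_{A_R}W+\frac CR\int_{A_R}W|u_n| .$$
The first term on the right tends to zero by (2.2) and (2.4). By Hölder's inequality, the second is at most
$$\frac CR\,\|W\|_{L^1(A_R)}^{1/4}\,\|W\|_{L^3(A_R)}^{3/4}\,\|u_n\|_{L^2(A_R)}\le CR^{-1+\frac13+\frac23}\,\|W\|_{L^3(A_R)}^{3/4}.$$
This tends to zero because $W\in L^3$. Hence $u\equiv0$. ∎

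## 5. Good spheres and the proof of Theorem B

From now on $u$ is a D-solution. We use the div–curl theorem of Coifman, Lions, Meyer and Semmes [5]: if $E,B\in L^2(\mathbb R^3;\mathbb R^3)$ satisfy $\operatorname{div}E=0$ and $\operatorname{curl}B=0$, then $E\cdot B$ lies in the Hardy space $\mathcal H^1\subset L^1$, with norm at most $C\|E\|_{L^2}\|B\|_{L^2}$. It has the following well-known consequence.

**Lemma 5.1.** *Every D-solution satisfies*
$$\|q\|_{L^3}+\|\nabla q\|_{L^{3/2}}+\|\nabla W\|_{L^{3/2}}+\|\nabla^2q\|_{L^1}\le C\|\nabla u\|_{L^2}^2 .$$

*Proof.* By the Sobolev and Hölder inequalities,
$$\|u\otimes u\|_{L^3}+\|\nabla(u\otimes u)\|_{L^{3/2}}\le C\|\nabla u\|_{L^2}^2 .$$
The first three bounds follow from the formula for $p$ in Lemma 2.1.

By the div–curl theorem, $-\Delta p=\sum_j\partial_ju\cdot\nabla u_j$ lies in $\mathcal H^1$. The Riesz transforms are bounded on $\mathcal H^1$, so $\mathcal R_k\mathcal R_l(-\Delta p)$ lies in $L^1$ with the required bound. It differs from $\partial_k\partial_lp$ by a harmonic function in $L^1+W^{-2,3}$, and such a function is zero. ∎

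We also use the embedding $W^{2,1}\subset L^\infty$ in two dimensions. On the unit square $Q$ it reads
$$\sup_Q|G|\le\int_Q\big(|G|+|\partial_1G|+|\partial_2G|+|\partial_1\partial_2G|\big). \tag{5.1}$$
This follows by applying $\sup|G|\le\int_0^1(|G|+|G'|)$ in each variable. Using finitely many charts, we also get $\|G\|_{L^\infty(S_1)}\le C\|G\|_{W^{2,1}(S_1)}$.

For $R\ge1$, define
$$N_R=|\nabla^2q|+\frac{|\nabla q|+|\nabla W|}R+\frac q{R^2},\qquad \varepsilon(R)=\frac1R+\int_{A_R}N_R\,dx .$$
By Hölder's inequality, the last integral is bounded by a constant times the four norms in Lemma 5.1, taken over $A_R$. Hence $\varepsilon(R)>0$ and $\varepsilon(R)\to0$ as $R\to\infty$.

**Lemma 5.2.** *Let $R\ge1$ and $0\le F\in L^1(A_R)$. There is $\rho\in(R,2R)$ such that*
$$\int_{S_\rho}F\le\frac3R\int_{A_R}F,\qquad \int_{S_\rho}N_R\le\frac{3\varepsilon(R)}R, \tag{5.2}$$
$$\sup_{S_\rho}q\le\frac{C\varepsilon(R)}R, \tag{5.3}$$
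$$\int_{B_R}|\omega|^2\le\int_{S_\rho}Wu_n+3\varepsilon(R). \tag{5.4}$$

*Proof.* By Chebyshev's inequality, each inequality in (5.2) fails on a set of radii of measure at most $R/3$. Choose $\rho$ for which both hold.

Apply the embedding on $S_1$ to $y\mapsto q(\rho y)$. This gives
$$\sup_{S_\rho}q\le C\int_{S_\rho}\big(|\nabla^2q|+\rho^{-1}|\nabla q|+\rho^{-2}q\big)\le C\int_{S_\rho}N_R,$$
which proves (5.3).

Integrating (2.1) over $B_\rho$ gives
$$\int_{B_\rho}|\omega|^2=\int_{S_\rho}(Wu_n-\partial_nW).$$
Since $\int_{S_\rho}|\nabla W|\le R\int_{S_\rho}N_R\le3\varepsilon(R)$, we obtain (5.4). ∎

**Proof of Theorem B.** Apply Lemma 5.2 with $F=W+u_n^2$. By (3.4) and (5.2),
$$\int_{S_\rho}F\le C(1+M(R)).$$
Since $W\le q$, we have $W|u_n|\le q^{1/2}W^{1/2}|u_n|\le\frac12q^{1/2}F$. Hence (5.3) and (5.4) give
$$\int_{B_R}|\omega|^2\le C\,\varepsilon(R)^{1/2}\,\frac{1+M(R)}{R^{1/2}}+3\varepsilon(R).$$
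The right side tends to zero along any sequence $R\to\infty$ on which $R^{-1/2}M(R)$ is bounded. Hence $u\equiv0$.

It remains to check the two particular cases. If $|\Gamma|\le C(1+|x|)^{1/4}$, then $\int_{B_R}\Gamma^2\le CR^{7/2}$ for $R\ge1$. If $u_\theta\in L^{4,\infty}$, then
$$\int_{B_R}\Gamma^2\le R^2\int_{B_R}u_\theta^2\le CR^2|B_R|^{1/2}\le CR^{7/2}.$$
In both cases (3.5) applies with $\beta=1/2$. ∎

## 6. Axisymmetric flows

For an axisymmetric flow, the restriction of $q$ to a sphere is a function of one variable, and interpolation improves (5.3). This interpolation degenerates at the poles. We therefore first prove an estimate that gives extra weight to the axis.

### 6.1 A weighted bound for the pressure

**Lemma 6.1.** *Let $u$ be a D-solution, let $R>0$, and put $g=r^{-1/2}(R^2+|x|^2)^{-3/4}$. Then*
$$\int_{B_{2R}}r^{-1/2}q\,dx\le CR^{3/2}\int_{\mathbb R^3}g\,u_\theta^2\,dx+CR\,\|\nabla u\|_{L^2}. \tag{6.1}$$

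*Proof.* Let $f$ be as in Section 3, and set
$$\varphi=rg=r^{1/2}f^{3/4},\qquad X=\varphi\,e_r .$$
Off the axis, with $v=u_re_r+u_ze_z$, we have
$$\operatorname{div}X=g+\partial_r\varphi,\qquad u_iu_j\partial_jX_i=g\,u_\theta^2+(v\cdot e_r)(v\cdot\nabla\varphi).$$
The largest eigenvalue of the quadratic form $v\mapsto(v\cdot e_r)(v\cdot\nabla\varphi)$ is $\frac12(\partial_r\varphi+|\nabla\varphi|)$, which is nonnegative. Since $|v|^2\le2q$, it follows that
$$T[X]\ge(g-|\nabla\varphi|)\,q-g\,u_\theta^2. \tag{6.2}$$

Now $\nabla\varphi=g\,(\tfrac12e_r-\tfrac32rfx)$. Using $|x|^2f\le1$ and $r^2f\le1-R^2f$, we find
$$\frac{|\nabla\varphi|^2}{g^2}=\frac14-\frac32r^2f+\frac94r^2|x|^2f^2\le\frac14+\frac34r^2f\le1-\frac34R^2f .$$
Therefore
$$g-|\nabla\varphi|\ge\tfrac38R^2fg. \tag{6.3}$$

The field $X$ is continuous, is smooth off the axis, and satisfies $|X|\le1/|x|$ and $|\nabla X|\le\sqrt2\,g$. Moreover $g\in L^2$, with $\|g\|_{L^2}=CR^{-1/2}$ by scaling. Thus $\chi_LX\in W^{1,2}$ is admissible in (2.3), and
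$$\Big|\int T[\chi_LX]\Big|\le\|\nabla u\|_{L^2}\|\nabla(\chi_LX)\|_{L^2}\le C\|\nabla u\|_{L^2}\big(R^{-1/2}+L^{-1/2}\big).$$
Combine this with (2.5), (6.2) and (6.3), and let $L\to\infty$. We obtain
$$\frac38\int R^2fg\,q\le\int g\,u_\theta^2+CR^{-1/2}\|\nabla u\|_{L^2}.$$
On $B_{2R}$ we have $R^2fg\ge cR^{-3/2}r^{-1/2}$ with $c>0$. This proves (6.1). ∎

### 6.2 Proof of Theorem C(a)

Here constants may depend on $K$ and $\|\nabla u\|_{L^2}$. Let $R\ge1$ and write $\varepsilon=\varepsilon(R)$. The function $q$ is axisymmetric, by the formula for $p$ in Lemma 2.1.

*Step 1: choice of a sphere.* By (1.2) and a dyadic decomposition,
$$\int g\,u_\theta^2\le C\sum_{j\ge0}(2^jR)^{-3/2+11/10}\le CR^{-2/5}.$$
Lemma 6.1 then gives $\int_{B_{2R}}r^{-1/2}q\le CR^{11/10}$. Apply Lemma 5.2 with $F=r^{-1/2}q$. We obtain $\rho\in(R,2R)$ satisfying (5.2)–(5.4) and
$$\int_{S_\rho}r^{-1/2}q\le CR^{1/10}. \tag{6.4}$$

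*Step 2: a pointwise bound.* We claim that
$$rq\le C\varepsilon^{1/2}R^{-1/5}\qquad\text{on }S_\rho. \tag{6.5}$$
For $0\le t\le\pi$, put $G(t)=q(\rho\sin t,0,\rho\cos t)$. Set
$$a=R^{-7/5},\qquad b=\varepsilon/R,\qquad \delta=\sqrt{a/b}.$$
On $S_\rho$ we have $r=\rho\sin t$, $\ dS=2\pi\rho^2\sin t\,dt$, and $|G''|\le\rho^2|\nabla^2q|+\rho|\nabla q|$. Hence (6.4), (5.2) and (5.3) give, respectively,
$$\int_0^\pi G\,(\sin t)^{1/2}\,dt\le Ca,\qquad \int_0^\pi|G''|\sin t\,dt\le Cb,\qquad \sup G\le Cb .$$

Let $0<t\le\pi/2$. If $t\le2\delta$, then $tG(t)\le C\delta b=C\sqrt{ab}$.

If $t>2\delta$, put $J=[t-\delta,t]$. Then $\sin s\ge t/\pi$ for $s\in J$. The one-dimensional Sobolev inequality, scaled to $J$, gives
$$G(t)\le C\Big(\frac1\delta\int_JG+\delta\int_J|G''|\Big)\le C\Big(\frac a{\delta\,t^{1/2}}+\frac{\delta b}t\Big)\le\frac{C\sqrt{ab}}t .$$

The same argument applies to $G(\pi-t)$. Thus $G(t)\sin t\le C\sqrt{ab}=C\varepsilon^{1/2}R^{-6/5}$ on $[0,\pi]$. Multiplying by $\rho$ proves (6.5).

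*Step 3: the energy flux.* By (2.2), $W|u_n|\le\sqrt2\,q^{3/2}$. By (6.4) and (6.5),
$$\int_{S_\rho}q^{3/2}\le\sup_{S_\rho}(rq)^{1/2}\int_{S_\rho}r^{-1/2}q\le C\varepsilon^{1/4}R^{-1/10}R^{1/10}=C\varepsilon^{1/4}.$$
Now (5.4) gives
$$\int_{B_R}|\omega|^2\le C\varepsilon(R)^{1/4}+3\varepsilon(R)\to0 .$$
Hence $u\equiv0$.

*Step 4: the particular cases.* If $|u_\theta|\le Cr^{-7/10}$, then (1.2) holds because $\int_{B_R}r^{-19/10}\,dx=CR^{11/10}$. If $u_\theta\in L^{30/7}$, then Hölder's inequality gives
$$\int_{B_R}r^{-1/2}u_\theta^2\le\|u_\theta\|_{L^{30/7}}^2\,\|r^{-1/2}\|_{L^{15/8}(B_R)}=C\|u_\theta\|_{L^{30/7}}^2\,R^{11/10}.$$
This completes the proof. ∎

### 6.3 Proof of Theorem C(b)

Fix $x$ with $r=|x'|>0$. Let
$$\mathcal T_x=\{y:\ r<|y'|<2r,\ \ z<y_3<z+r\},$$
a solid ring of volume $3\pi r^3$. Apply (5.1), rescaled, to $q$ on the meridional square $[r,2r]\times[z,z+r]$. Passing to three-dimensional integrals and using Hölder's inequality, we get
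$$\begin{aligned}r\,q(x)&\le C\int_{\mathcal T_x}\Big(|\nabla^2q|+\frac{|\nabla q|}r+\frac q{r^2}\Big)dy\\&\le C\big(\|\nabla^2q\|_{L^1(\mathcal T_x)}+\|\nabla q\|_{L^{3/2}(\mathcal T_x)}+\|q\|_{L^3(\mathcal T_x)}\big).\end{aligned}$$
By Lemma 5.1, the right side is at most $C\|\nabla u\|_{L^2}^2$.

Every $y\in\mathcal T_x$ satisfies $|x|\le2r+|y_3|\le3|y|$. So the right side also tends to zero as $|x|\to\infty$. Since $|u|^2+|p|\le3q$ by (2.2), both assertions follow. ∎

## References

1. D. Chae, P. Constantin, *Remarks on a Liouville-type theorem for Beltrami flows*, Int. Math. Res. Not. (2015).
2. D. Chae, S. Weng, *Liouville type theorems for the steady axially symmetric Navier–Stokes and magnetohydrodynamic equations*, Discrete Contin. Dyn. Syst. 36 (2016); arXiv:1512.03491.
3. D. Chae, J. Wolf, *On Liouville type theorems for the steady Navier–Stokes equations in $\mathbb R^3$*, J. Differential Equations 261 (2016).
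4. H. J. Choe, B. J. Jin, *Asymptotic properties of axis-symmetric D-solutions of the Navier–Stokes equations*, J. Math. Fluid Mech. 11 (2009).
5. R. Coifman, P.-L. Lions, Y. Meyer, S. Semmes, *Compensated compactness and Hardy spaces*, J. Math. Pures Appl. 72 (1993).
6. J. Frehse, M. Růžička, *On the regularity of the stationary Navier–Stokes equations*, Ann. Scuola Norm. Sup. Pisa 21 (1994).
7. G. P. Galdi, *An Introduction to the Mathematical Theory of the Navier–Stokes Equations: Steady-State Problems*, 2nd ed., Springer, 2011.
8. G. Koch, N. Nadirashvili, G. Seregin, V. Šverák, *Liouville theorems for the Navier–Stokes equations and applications*, Acta Math. 203 (2009).
9. M. Korobkov, K. Pileckas, R. Russo, *The Liouville theorem for the steady-state Navier–Stokes problem for axially symmetric 3D solutions in absence of swirl*, J. Math. Fluid Mech. 17 (2015).
10. Z. Lei, X. Ren, Q. S. Zhang, *A Liouville theorem for axi-symmetric Navier–Stokes equations on $\mathbb R^2\times\mathbb T^1$*, Math. Ann. 383 (2022).
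11. Z. Lei, Q. S. Zhang, *A Liouville theorem for the axially-symmetric Navier–Stokes equations*, J. Funct. Anal. 261 (2011).
12. Z. Lei, Q. S. Zhang, N. Zhao, *Improved Liouville theorems for axially symmetric Navier–Stokes equations*, arXiv:1701.00868.
13. J. Leray, *Étude de diverses équations intégrales non linéaires et de quelques problèmes que pose l'hydrodynamique*, J. Math. Pures Appl. 12 (1933).
14. C. Liu, W. Luo, *Liouville theorems for the stationary Navier–Stokes equations under partial component conditions*, arXiv:2610.34780.
15. A. I. Nazarov, N. N. Ural'tseva, *The Harnack inequality and related properties for solutions of elliptic and parabolic equations with divergence-free lower-order coefficients*, St. Petersburg Math. J. 23 (2012).
16. G. Seregin, *Local regularity of axisymmetric solutions to the Navier–Stokes equations*, Anal. Math. Phys. 10 (2020).
17. G. Seregin, V. Šverák, *Navier–Stokes equations with lower bounds on the pressure*, Arch. Ration. Mech. Anal. 163 (2002).
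18. G. Vergara-Hermosilla, *Liouville theorems for stationary Navier–Stokes equations via the radial velocity component*, arXiv:2605.05647.
19. W. Wang, *Remarks on Liouville type theorems for the 3D steady axially symmetric Navier–Stokes equations*, J. Differential Equations 266 (2019); arXiv:1805.02972.
20. W. Wang, G. Yang, *New decay estimates and Liouville type theorems for the 3D axisymmetric stationary Navier–Stokes equations*, arXiv:2608.06040.
21. S. Weng, *Decay properties of axially symmetric D-solutions to the steady Navier–Stokes equations*, J. Math. Fluid Mech. 20 (2018); arXiv:1511.00752.
22. N. Zhao, *A Liouville type theorem for axially symmetric D-solutions to steady Navier–Stokes equations*, Nonlinear Anal. 187 (2019); arXiv:1805.03845.
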